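\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\I}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}

\title{Pointwise asymptotics of the two-point function\\ of the stationary ASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the asymmetric simple exclusion process in equilibrium, for any density and any
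non-zero drift. We prove a local limit theorem for the height function, with a complete
expansion in powers of $t^{-1/3}$ around the Baik--Rains density, and a complete expansion
of every moment. We deduce that the two-point function converges to the KPZ scaling function
pointwise, uniformly over the lattice, again with a complete expansion. Earlier results gave
convergence after integration against a test function. We also compute the leading correction
and show that the exact rate of convergence is $t^{-2/3}$ at density $1/2$ and $t^{-1/3}$ at
all other densities.
\end{abstract}

\section{Introduction and results}

The asymmetric simple exclusion process (ASEP) is a Markov process on configurations
$\eta\in\{0,1\}^\Z$, where $\eta_j=1$ marks a particle at site $j$. Fix $q\in[0,1)$. Each
particle attempts a step to the right at rate $1/(1-q)$ and a step to the left at rate
$q/(1-q)$. Attempts to enter an occupied site are discarded. Up to a reflection and a change
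of time unit, this covers every nearest-neighbor exclusion process with non-zero drift. The
case $q=0$ is the TASEP. We start from the Bernoulli product measure of density
$\rho\in(0,1)$, which is invariant, and we write
\[
\chi=\rho(1-\rho),\qquad v=1-2\rho .
\]
The two-point function is $S(j,t)=\EE(\eta_j(t)\eta_0(0))-\rho^2$.

Let $J_t(0)$ be the net number of jumps from $0$ to $1$ up to time $t$, and define $J_t(j)$
for all $j$ by $J_t(j-1)-J_t(j)=\eta_j(t)$. The height function is $h_t(j)=j+2J_t(j)$, and
$\EE J_t(j)=\chi t-\rho j$. Let $Q(t)$ be the position of a second class particle started at
the origin. These objects are related by the identities \cite{PS02,BS07,BS10}
\begin{equation}\label{eq:ident}
S(j,t)=\chi\,\Pb(Q(t)=j),\qquad \Var J_t(j)=\chi\,\EE|Q(t)-j|,\qquad \EE Q(t)=vt .
\end{equation}
In particular $S=\frac12\Delta\Var J_t$, where $\Delta$ is the discrete Laplacian. Throughout
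the paper, $t\ge1$ and $j,n\in\Z$ are linked to scaled variables by
\begin{equation}\label{eq:scaling}
\e=(\chi^2t)^{-1/3},\qquad \sigma=2\chi^{1/3}t^{2/3}=\frac{2}{\chi\e^2},\qquad
w=\frac{j-vt}{\sigma},\qquad s=\e(\chi t-\rho j-n).
\end{equation}
The scaled height $H_t(j)=\e(\chi t-\rho j-J_t(j))$ equals $s$ exactly when $J_t(j)=n$.

The scale $t^{2/3}$ was predicted in \cite{BKS85} and established in \cite{BS10}. Let $F_w$ be
the Baik--Rains distribution \cite{BR00}, in the mean zero normalization of
\cite{FS06,BFP14}, and put
\[
g(w)=\int_\R s^2\,dF_w(s),\qquad m_3(w)=\int_\R s^3\,dF_w(s).
\]
Pr\"ahofer and Spohn \cite{PS02,PS04} conjectured the scaling form
\begin{equation}\label{eq:conj}
\sigma S(j,t)\simeq\frac{\chi}{4}\,g''(w).
\end{equation}
For the TASEP, Ferrari and Spohn \cite{FS06} proved that the law of $H_t(j)$ converges to
$F_w$. Baik, Ferrari and P\'ech\'e \cite{BFP14} proved that its moments converge, and deduced
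\eqref{eq:conj} after integration against a smooth function of $w$. They remarked that a
refinement of their analysis could give pointwise convergence for the TASEP, but did not carry
it out. For $q>0$, convergence in law is due to Aggarwal \cite{Agg18}, who also remarked that
his estimates give an error $O(t^{-1/3})$ for the distribution function. Landon and Sosoe
\cite{LS23} proved tail bounds which extend the convergence of moments, and the integrated
form of \eqref{eq:conj}, to $q>0$. See \cite{ACH24} for the two-point function with several
species, and \cite{BD26} for an exact formula for the law of $Q(t)$ with general initial data.
Corrections to the limit laws of other KPZ problems are studied in \cite{FF11,Bor24}.

To our knowledge, no proof of \eqref{eq:conj} at a single site has appeared, even for the
TASEP. It does not follow from the convergence of moments: $S$ is a second difference with
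step $1/\sigma$ in $w$, so one needs $\Var H_t(j)$ up to an error $o(t^{-4/3})$. We obtain all
moments, and the individual probabilities, up to any power of $t$. Constants may depend on
$\rho$ and $q$, and any further dependence is shown by subscripts.

\begin{theorem}\label{thm:height}
There are entire functions $p_k(s,w)$, $k\ge0$, with $p_0(s,w)=F_w'(s)$, and constants
$c,C>0$, such that for all $K\ge0$, $t\ge1$ and $j,n\in\Z$,
\begin{equation}\label{eq:local}
\Big|\e^{-1}\Pb(J_t(j)=n)-\sum_{k<K}\e^kp_k(s,w)\Big|\le C_K\,\e^K e^{C|w|^3-c|s|}.
\end{equation}
Each derivative of each $p_k$ is $O(e^{C|w|^3-c|s|})$ on $\R^2$. For every $\ell\in\mathbb N$,
\begin{equation}\label{eq:moments}
\Big|\EE H_t(j)^\ell-\sum_{k<K}\e^k\int_\R s^\ell p_k(s,w)\,ds\Big|
\le C_{K,\ell}\,\e^Ke^{C|w|^3}.
\end{equation}
\end{theorem}

For the two-point function the expansion is uniform over the whole lattice.

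\begin{theorem}\label{thm:S}
There are smooth functions $f_k$, $k\ge0$, with $f_0=g''/4$, and a constant $c>0$, such that
for all $K\ge0$, $t\ge1$ and $j\in\Z$,
\begin{equation}\label{eq:S}
\Big|\sigma S(j,t)-\chi\sum_{k<K}\e^kf_k(w)\Big|
\le C_K\,\e^K\exp\big(-c\min\{|w|^3,|j-vt|\}\big).
\end{equation}
Each derivative of each $f_k$ is $O(e^{-c|w|^3})$.
\end{theorem}

By \eqref{eq:ident}, this is a local limit theorem for the second class particle. It can be
summed over $j$, so it also gives expansions in $\ell^1(\Z)$ and for all moments of $Q(t)$.
Our last result identifies the first correction.

\begin{theorem}\label{thm:rate}
The functions $f_0,f_1,f_2$ do not depend on $q$. Set
\begin{equation}\label{eq:r12}
r_1=\frac w3\,(wg'-g)+\frac{m_3'}{12},\qquad
r_2=\frac{w^2}{10}\,(wg'-g)+\frac{11}{360}\,w\,m_3'-\frac{m_3}{30}.
\end{equation}
Then $f_1=v\,r_1''/4$, and if $\rho=1/2$ then $f_2=r_2''/4$. Neither $r_1''$ nor $r_2''$
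vanishes identically. Consequently
$\sup_{j}|\sigma S(j,t)-\frac\chi4g''(w)|$ is asymptotic to a positive multiple of $t^{-1/3}$
if $\rho\ne1/2$, and to a positive multiple of $t^{-2/3}$ if $\rho=1/2$.
\end{theorem}

The proofs use an exact formula. They do not cover exclusion processes with longer jumps, and
we make no claim of uniformity as $q\to1$.

\section{Setting and strategy of the proof}

We write $(x;q)_k=\prod_{0\le i<k}(1-xq^i)$ and $J=J_t(j)$. Let $\EE_{\beta_1,\beta_2}$ refer
to the ASEP started from independent occupation variables, with density $\beta_1/(1+\beta_1)$
on the sites $i\le0$ and density $\beta_2/(1+\beta_2)$ on the sites $i\ge1$. With
$\omega=\beta_2/\beta_1$, set
\begin{equation}\label{eq:T}
\cT=(\omega;q)_\infty\sum_{M\ge0}\frac{\omega^M}{(q;q)_M}\,
\EE_{\beta_1,\beta_2}\frac1{(-q^{J-M-n+1/2};q)_\infty}.
\end{equation}
For $q=0$ we read $1/(-q^{k+1/2};q)_\infty$ as $\mathbf 1_{k\ge0}$. Define
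\[
\cF(z)=(1+z)^je^{t/(1+z)}\frac{(\beta_2/z;q)_\infty}{(z/\beta_1;q)_\infty},\qquad
\vartheta(y)=\frac y{1-y}+\sum_{k\in\Z\setminus\{0\}}\frac{(-q^{1/2})^k\,y}{1-q^ky},
\]
where the last sum is omitted if $q=0$.

\begin{proposition}[Determinant formula]\label{prop:formula}
Let $0<\beta_2<\beta_1$. Let $\Gamma,\Gamma'$ be counterclockwise contours, each meeting every
ray from $0$ once, with $q\Gamma$ inside $\Gamma'$ and $\Gamma'$ inside $\Gamma$. Assume that
$\Gamma$ encloses $-1$ but not $\beta_1$, and that $\Gamma'$ encloses $\beta_2$ but not $-1$.
Then
\begin{equation}\label{eq:formula}
\cT=\sum_{N\ge0}\frac{(-1)^N}{(N!)^2}\oint_{\Gamma^N}\oint_{\Gamma'^N}
\det\Big[\vartheta\Big(\frac{z'_l}{z_i}\Big)\Big]\det\Big[\frac1{1-z'_l/z_i}\Big]
\prod_{i=1}^N\frac{z_i^n\cF(z_i)}{z_i'^{\,n}\cF(z_i')}\,\frac{dz_i\,dz_i'}{(2\pi\I)^2z_iz_i'} .
\end{equation}
\end{proposition}

This is a form of the identity of Aggarwal \cite[Section 4]{Agg18}. Our corrections are
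sensitive to a shift of $j$ by one site, so we include a proof with the present conventions in
Section~\ref{sec:formula}.

Given the Poisson clocks, $J$ depends only on the initial configuration in a finite interval,
and $|J|$ is at most $|j|$ plus the number of rings at the bond $(j,j+1)$. This number and the
length of the interval have all exponential moments. Hence the expectation of any function of
$J$ of at most exponential growth is an entire function of the two densities. Put
\[
\beta=\frac{\rho}{1-\rho},\qquad \beta_1=\beta e^{\e a},\qquad \beta_2=\beta e^{\e b}.
\]
It follows that $\cT/(a-b)$ is holomorphic for $|a|,|b|<\pi/\e$. Its value at $a=b=0$ is
$\e\cD(n)$, where
\[
\cD(n)=\EE\,\Upsilon(J-n),\qquad
\Upsilon(k)=\sum_{M\ge0}\frac{(q;q)_\infty}{(q;q)_M\,(-q^{k-M+1/2};q)_\infty}.
\]

The proof has two main steps. First we expand $\cD$, with errors that grow with
\[
\Lambda=\Lambda(s,w)=1+|w|+|s|^{1/2}.
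\]
What matters is that the rate of growth does not depend on the order of the expansion.

\begin{proposition}[Expansion]\label{prop:exp}
There are entire functions $D_k(s,w)$, with $D_0$ independent of $q$ and $\rho$, and a constant
$C_0$, such that for all $k$, $K$ and all multi-indices $\alpha$,
\[
|\partial^\alpha D_k|\le C_{k,\alpha}e^{C_0\Lambda^3}\quad\text{on }\R^2,\qquad
\Big|\e\cD(n)-\sum_{k<K}\e^kD_k(s,w)\Big|\le C_K\e^Ke^{C_0\Lambda^3}.
\]
\end{proposition}

Then we replace growth by decay. The next statement shows that a tail bound on a quantity is
inherited by all the terms of such an expansion, and by the remainders. In it, $d=2$ and
$\Lambda$ is as above, or $d=1$ and $\Lambda=1+|w|$.

\begin{proposition}[Transfer of tail bounds]\label{prop:transfer}
For $0<\e\le\e_0$ let $\Pi_\e$ be a function on a set $Y_\e\subset\R^d$ which comes within
distance $C\e$ of every point. Let $u_k$ be smooth functions such that, for all $k,K,\alpha$,
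\begin{equation}\label{eq:hyp}
|\partial^\alpha u_k|\le C_{k,\alpha}e^{C_0\Lambda^3}\ \text{ on }\R^d,\qquad
\Big|\Pi_\e-\sum_{k<K}\e^ku_k\Big|\le C_K\e^Ke^{C_0\Lambda^3}\ \text{ on }Y_\e .
\end{equation}
Assume that $|\Pi_\e|\le C\e^{-2}e^{-c\Lambda^3}$ on $Y_\e\cap\Omega\cap\{\Lambda\le2/\e\}$,
for some $\Omega\subset\R^d$. Then, at every point $y$ with $y+[-1,1]^d\subset\Omega$, both
bounds \eqref{eq:hyp} hold with $e^{-c\Lambda^3/32}$ in place of $e^{C_0\Lambda^3}$ and with
new constants, the second one provided that $\Lambda\le1/\e$.
\end{proposition}

The tail bounds come from Landon and Sosoe \cite[Theorems 2.4 and 2.5]{LS23}. With
$j_0=\lfloor vt\rfloor$, they state that
\begin{align*}
\Pb(|H_t(j_0)|\ge y)&\le Ce^{-cy^{3/2}}&&(1\le y\le ct^{2/3}),\\
\Pb(|Q(t)-vt|\ge\sigma y)&\le Ce^{-cy^3}&&(1\le y\le ct^{1/3}).
\end{align*}
By monotonicity the ranges extend to any multiple of $t^{2/3}$ and $t^{1/3}$. Beyond that we
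use that $|J_t(j_0)|-|j_0|$ and $|Q(t)|$ are dominated by Poisson variables of mean $Ct$.
Moreover $J_t(j)-J_t(j_0)$ is, up to sign, a sum of $|j-j_0|$ independent Bernoulli variables,
to which Hoeffding's inequality applies. Therefore
\begin{align}
\Pb(|H_t(j)|\ge y)&\le C\exp(-c\min\{y^{3/2},y/\e\})&&(y\ge1+w^2),\label{eq:tailH}\\
\Pb(|Q(t)-vt|\ge\sigma y)&\le C\exp(-c\min\{y^3,\sigma y\})&&(y\ge0).\label{eq:tailQ}
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
We first recover the law of $J$ from $\cD$. Let $\mu=\Delta\Upsilon$ and
$\Xi(y)=(-q^{1/2}y;q)_\infty(-q^{1/2}/y;q)_\infty$. Euler's identity and Ramanujan's
${}_1\psi_1$ sum \cite{GR04} give, for $0<|y|<1$,
\[
\sum_{M\ge0}\frac{y^M}{(q;q)_M}=\frac1{(y;q)_\infty},\qquad
\sum_{k\in\Z}\frac{y^k}{(-q^{k+1/2};q)_\infty}
=\frac{(q;q)_\infty\,\Xi(y)}{(y;q)_\infty\,\Xi(1)} .
\]
Hence
\[
\widehat\mu(y):=\sum_k\mu(k)y^k=\frac1y\,\frac{(q;q)^2_\infty}{(qy;q)^2_\infty}\,
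\frac{\Xi(y)}{\Xi(1)} .
\]
So $\mu$ is a probability distribution with exponential tails,\footnote{Its two ingredients,
a $q$-geometric law and a theta law, also appear in \cite{IMS22}.} and
$\Upsilon(k)=k_++O(1)$. The function $\widehat\mu$ has no zero near the unit circle. Thus
$1/\widehat\mu(y)=\sum_m\nu(m)y^m$ with $|\nu(m)|\le Ce^{-c|m|}$. Since
$\Delta\cD(n)=\sum_k\mu(k)\Pb(J=n+k)\in[0,1]$, we get
\[
\Pb(J=n)=\sum_m\nu(m)\,\Delta\cD(n+m).
\]
The terms with $|m|>1/\e$ contribute $O(e^{-c/\e})$. In the others $s$ is shifted by a bounded
amount, and we apply Proposition~\ref{prop:exp} with $K+2$ terms, followed by Taylor's formula.
This gives \eqref{eq:hyp} for $\Pi_\e=\e^{-1}\Pb(J=n)$ and $u_k=p_k$, with a larger $C_0$
independent of $K$. The $p_k$ are defined by the identity of formal series
\begin{equation}\label{eq:pk}
\sum_k\e^kp_k=A(\e\partial_s)\,\partial_s^2\sum_k\e^kD_k,\qquad
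A(y)=\frac{4\sinh^2(y/2)}{y^2\,\widehat\mu(e^{-y})}=1+O(y).
\end{equation}

By \eqref{eq:tailH}, Proposition~\ref{prop:transfer} applies with
$\Omega=\{|s|\ge1+w^2\}$. It proves \eqref{eq:local} and the bounds on the $p_k$ when
$|s|\ge C(1+w^2)$, except for \eqref{eq:local} in the case $\Lambda>1/\e$. In that case
$|s|\ge c\e^{-2}$, and each term on the left of \eqref{eq:local} is separately at most
$C_K\e^Ke^{-c|s|}$. When $|s|<C(1+w^2)$, all the bounds follow directly from \eqref{eq:hyp}.

To get \eqref{eq:moments}, multiply \eqref{eq:local} by $\e s^\ell$ and sum over $n$. By the
Euler--Maclaurin formula, the Riemann sums of $s^\ell p_k$ differ from the integrals by
$O(\e^Ke^{C|w|^3})$. Finally $p_0=\partial_s^2D_0$ does not depend on $q$, so $p_0=F_w'$ by the
limit theorem of \cite{FS06} for $q=0$.
\end{proof}

Since $\e\cD(n)=\EE(s-H_t(j))_++O(\e)$, we also obtain
\begin{equation}\label{eq:D0}
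D_0(s,w)=\int_\R(s-y)_+\,dF_w(y).
\end{equation}

\section{Proof of Proposition~\ref{prop:exp}: asymptotic expansion}

\subsection{Choice of the contours}

Write $z=\beta e^\theta$, $u=z/(1+z)$ and $\lambda(\theta)=\log(1-\rho+\rho e^\theta)$, for
$|\IM\theta|\le\pi$. Define
\[
\varphi(\theta)=\chi^{-2}\big(v\lambda(\theta)-u+\rho+\rho^2\theta\big),\qquad
\psi(\theta)=\chi^{-1}(\lambda(\theta)-\rho\theta).
\]
Then $\varphi(0)=0$ and $\varphi'=\chi^{-2}(u-\rho)^2$. For a parameter $\tau$, set
\[
\Phi_\tau(Z)=\tau^{-3}\varphi(\tau Z)+2w\tau^{-2}\psi(\tau Z)-sZ,\qquad
G_\tau(Z)=e^{\Phi_\tau(Z)}\frac{(e^{\tau(b-Z)};q)_\infty}{(e^{\tau(Z-a)};q)_\infty},
\]
and $\kappa_1(y)=\tau\vartheta(e^{-\tau y})$, $\kappa_2(y)=\tau/(1-e^{-\tau y})$. These
functions are holomorphic at $\tau=0$, where $\kappa_1=\kappa_2=1/y$ and
\[
\Phi_0(Z)=\frac{Z^3}3+wZ^2-sZ,\qquad G_0(Z)=e^{\Phi_0(Z)}\,\frac{Z-b}{a-Z}.
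\]
By \eqref{eq:scaling}, $z^n\cF(z)$ is a constant multiple of $G_\e(Z)$ when $\theta=\e Z$. So
\eqref{eq:formula} becomes
\begin{equation}\label{eq:series}
\sum_{N\ge0}\frac{(-1)^N}{(N!)^2}\int\det[\kappa_1(Z_i-W_l)]\det[\kappa_2(Z_i-W_l)]
\prod_{i=1}^N\frac{G_\tau(Z_i)}{G_\tau(W_i)}\,\frac{dZ_i\,dW_i}{(2\pi\I)^2},
\end{equation}
with $\tau=\e$. As in \cite{AB19,Agg18}, we place the contours near a level line of
$\RE\varphi$.

\begin{lemma}\label{lem:contour}
There are even Lipschitz functions $X_\pm$ on $[-\pi,\pi]$ such that $X_\pm(y)=\pm|y|/2$ near
$0$, $\;0<X_+-X_-<\log(1/q)$ away from $0$, $\;X_-(\pi)<-\log\beta<X_+(\pi)$, and
\[
\pm\RE\varphi(X_\pm(y)+\I y)\le-c|y|^3 .
\]
\end{lemma}

\begin{proof}
Fix $y\in(0,\pi)$ and let $\theta=x+\I y$. As $x$ increases, $u$ follows a circular arc from
$0$ to $1$ in the upper half plane, so $\arg(u-\rho)$ decreases from $\pi$ to $0$. Let
$x_-(y)<x_+(y)$ be the points where it equals $3\pi/4$ and $\pi/4$. Between them
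$\partial_x\RE\varphi=\RE\varphi'<0$. Moreover $x_\pm(y)=\pm y+o(y)$ as $y\to0$, and
\[
\frac d{dy}\RE\varphi(x_\pm(y)+\I y)=-\IM\varphi'=\mp\chi^{-2}|u-\rho|^2 .
\]
Hence $\RE\varphi$ is positive at $x_-$, negative at $x_+$, and has a single zero $x_0(y)$ in
between. This zero is continuous in $y$, and $x_0(y)=o(y)$ because $\varphi\sim\theta^3/3$.

As $y\to\pi$, both $x_\pm(y)$ tend to $-\log\beta$, which corresponds to $z=-1$. Take $y_1$
close to $\pi$. On $(0,y_1]$ choose $X_+\in(x_0,x_+]$ and $X_-\in[x_-,x_0)$, at distance less
than $\frac12\log(1/q)$ from $x_0$, equal to $\pm y/2$ near $0$ and to $x_\pm$ at $y_1$. Extend
them as constants on $[y_1,\pi]$. On these last two segments
$u=(\theta+\log\beta-\I\pi)^{-1}+O(1)$, so $\pm\RE u\ge|u|/2$, while
$\chi^2\RE\varphi=-\RE u+O(\log|u|)$. Thus $\RE\varphi$ has the required strict sign for all
$y\in(0,\pi]$. The bound follows from compactness and $\varphi\sim\theta^3/3$.
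\end{proof}

For real $b<0<a$, the curves $\theta=X_\pm(y)+\I y$, pulled slightly apart at $0$, give
admissible contours $\Gamma$ and $\Gamma'$. We now adapt them to $(s,w)$ near the origin. Let
$\delta=\Lambda^{-2}$, and assume that $w\ge0$. For $w<0$ the argument is the mirror image, with
the roles of $(Z,a)$ and $(W,b)$ exchanged. Define upward vertical lines $L_\pm$ and a number
$\iota$ by
\[
L_\pm=-w\pm\delta+\I\R,\ \ \iota=1\quad\text{if }w\ge5\delta;\qquad
L_\pm=\pm6\delta+\I\R,\ \ \iota=0\quad\text{if }w<5\delta .
\]
Both lines avoid the disc $|Z|\le3\delta$. They lie on either side of $-w$, at a distance
between $\delta$ and $11\delta$ from it.

Let $R\ge C\Lambda^3$ and $\e\le R^{-5}$, with $C$ large. In the $Z$-plane, replace the parts of
the two contours with $|\IM Z|\le R$ by the corresponding parts of $L_\pm$, joined to the rest
by horizontal segments. Let $C_a,C_b$ be small circles around $a,b$, and let $C_*$ be the circle
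$|Z|=2\delta$, all counterclockwise. For $|a|,|b|<3\delta/2$, the deformation leaves circles
behind, and the cycles near the origin become
\begin{equation}\label{eq:cycles}
Z\in L_+-C_a+\iota C_*,\qquad W\in L_-+C_b .
\end{equation}
With these cycles, \eqref{eq:series} is holomorphic on the connected set
$\{|a|,|b|<3\delta/2,\ a\ne b\}$. It therefore equals $\cT$ on all of this set. By Cauchy's
formula,
\begin{equation}\label{eq:torus}
\e\cD(n)=\oint_{|a|=\delta}\oint_{|b|=\delta/2}\frac{\cT}{a-b}\,\frac{db\,da}{(2\pi\I)^2ab}.
\end{equation}
From now on $(a,b)$ lies on this torus, and $C_a,C_b$ have radius $\delta/8$.

\subsection{Estimates on the determinant}

Let $\cT_R(\tau)$ be the series \eqref{eq:series} over the cycles \eqref{eq:cycles}, with the
lines cut to $|\IM Z|\le R$. With these cycles frozen, we allow $\tau$ to be complex with
$|\tau|\le R^{-5}$, and we allow $s$ and $w$ to move by complex amounts of size at most
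$R^{-5}$. Then $\cT_R$ is holomorphic in $(\tau,s,w)$.

\begin{lemma}\label{lem:det}
There is a constant $C$ such that, for $R\ge C\Lambda^3$ and on this polydisc,
\[
|\cT_R|\le e^{C\Lambda^3},\qquad
|\cT_{R'}-\cT_R|\le e^{C\Lambda^3-R}\quad(R\le R'\le2R).
\]
If $\e\le R^{-5}$ and $(s,w)$ is given by \eqref{eq:scaling}, then also
$|\cT-\cT_R(\e)|\le e^{C\Lambda^3-R}$.
\end{lemma}

\begin{proof}
Divide $G_\tau$ by $e^{\Phi_0(-w)}$, which does not change the series. For $|Z|\le4R$ we have
$|\Phi_\tau-\Phi_0|\le C$, also after moving $s$ and $w$, and the ratio of infinite products in
$G_\tau$ is comparable to $|Z-b|/|Z-a|$. With $Y=Z+w$,
\begin{equation}\label{eq:cubic}
\Phi_0(Z)-\Phi_0(-w)=\tfrac13Y^3-(s+w^2)Y,\qquad |s+w^2|\le\delta^{-1}.
\end{equation}
Therefore, on the cut lines,
\[
|G_\tau(Z)|\le Ce^{-\delta(\IM Z)^2},\qquad |G_\tau(W)|^{-1}\le Ce^{-\delta(\IM W)^2}.
\]
On the circles both quantities are at most $e^{C\Lambda^3}$. On all the cycles,
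$|\kappa_i(Z-W)|\le C/|Z-W|\le C/\delta$.

Replace $C_b$ by a point mass at $b$, weighted by the residue of $1/G_\tau$. By the
Cauchy--Binet formula, $\cT_R=\det(1-\mathsf K)$, where $\mathsf K=\mathsf K_1\mathsf K_2$ acts
on $L^2$ of the $W$-cycle. Here $\mathsf K_2$ maps to $L^2$ of the $Z$-cycle, $\mathsf K_1$ maps
back, and the kernel of $\mathsf K_i$ has modulus
$(2\pi)^{-1}|G_\tau(Z)/G_\tau(W)|^{1/2}|\kappa_i(Z-W)|$. Both factors have Hilbert--Schmidt norm
at most $e^{C\Lambda^3}$.

Let $\mathsf K'$ be the part of $\mathsf K$ in which all three variables lie on the lines. Its
trace norm satisfies
\[
\|\mathsf K'\|_1\le C\iint\frac{e^{-\delta x^2-\delta y^2}}{\delta^2+(x-y)^2}\,dx\,dy
\le C\delta^{-3/2}=C\Lambda^3 .
\]
The difference $\mathsf K-\mathsf K'$ has rank at most $3$. Indeed, it consists of the row and
the column of the point $b$, and of a multiple of the residue at $Z=a$, which is the only pole
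inside $C_*$ when both $W$-variables lie on $L_-$. The singular values therefore satisfy
$s_{i+3}(\mathsf K)\le s_i(\mathsf K')$, and
\begin{equation}\label{eq:weyl}
|\det(1-\mathsf K)|\le\prod_i(1+s_i(\mathsf K))
\le(1+\|\mathsf K\|)^3e^{\|\mathsf K'\|_1}\le e^{C\Lambda^3}.
\end{equation}
The same bound holds if we add to $\mathsf K$ any operator $\mathsf E$ with
$\|\mathsf E\|_1\le1$. By the Schwarz lemma, this changes the determinant by at most
$e^{C\Lambda^3}\|\mathsf E\|_1$.

Extending the lines from $R$ to $R'$ adds an operator of trace norm at most
$e^{C\Lambda^3-c\delta R^2}$. This is at most $e^{-R}$ if $R/\Lambda^3$ is large enough. The
same is true when we add the remaining parts of the contours of $\cT$. On the horizontal
segments $Y=x\pm\I R$ with $\delta\le|x|\le3R/5$, and \eqref{eq:cubic} bounds $|G_\e(Z)|$ and
$|G_\e(W)|^{-1}$ by $Ce^{-|x|R^2/2}$. On the curves of Lemma~\ref{lem:contour} we have
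$|Z|\ge R$ and
\[
\pm\RE\Phi_\e(Z)\le-c|Z|^3+C|w||Z|^2+|s||Z|\le-c|Z|^3/2 .
\]
There the ratio of infinite products is bounded above and below. The bound
$|\kappa_i|\le C/\delta$ persists, because $X_+-X_-<\log(1/q)$ keeps us away from the other
poles of $\vartheta$.
\end{proof}

\subsection{The coefficients}\label{sec:coef}

Let $T_{k,R}$ be the coefficient of $\tau^k$ in $\cT_R$. By Lemma~\ref{lem:det} and Cauchy's
estimates, $T_{k,R}$ converges as $R\to\infty$ to a limit $T_k(s,w;a,b)$, and for
$R\ge C\Lambda^3$,
\[
|\partial^\alpha T_{k,R}|\le C_{\alpha}R^{5(k+|\alpha|)}e^{C\Lambda^3},\qquad
|\partial^\alpha(T_k-T_{k,R})|\le C_{k,\alpha}R^{5(k+|\alpha|)}e^{C\Lambda^3-R}.
\]
The choice $R=C\Lambda^3$ gives $|\partial^\alpha T_k|\le C_{k,\alpha}e^{(C+1)\Lambda^3}$.

By Hadamard's inequality and dominated convergence, $T_k$ is the series \eqref{eq:series} over
the full cycles \eqref{eq:cycles}, with each integrand replaced by its $k$-th Taylor coefficient.
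These coefficients have poles only at $Z_i=a$, $W_i=b$ and $Z_i=W_l$, and they grow polynomially
relative to $\prod_iG_0(Z_i)/G_0(W_i)$. By Cauchy's theorem, we may therefore use fixed cycles
instead: the rays from $3$ at angles $\pm\pi/3$ together with $-C_a$, and the rays from $-3$ at
angles $\pm2\pi/3$ together with $C_b$. So $T_k$ does not depend on our choice of lines, is
entire in $(s,w)$, and is holomorphic for $|a|,|b|<2$, $a\neq b$. Define $D_k$ by the right side
of \eqref{eq:torus} with $T_k$ in place of $\cT$. It does not depend on $\delta$, it satisfies
the required bounds, and $D_0$ involves neither $q$ nor $\rho$.

Suppose that $\e$ is small and $\Lambda\le\e^{-1/40}$, and take $R=\e^{-1/10}$. Then
$\cT_R$ is bounded by $e^{C\Lambda^3}$ for $|\tau|\le\e^{1/2}$. Its Taylor polynomial with $2K$
terms, evaluated at $\tau=\e$, therefore has error at most $C_K\e^Ke^{C\Lambda^3}$. Together with
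the bounds above, this gives
\begin{equation}\label{eq:Texp}
\Big|\cT-\sum_{k<K}\e^kT_k\Big|\le C_K\e^Ke^{(C+1)\Lambda^3},
\end{equation}
and we conclude by \eqref{eq:torus}. In the remaining cases $\e^Ke^{\Lambda^3}$ dominates every
power of $\Lambda/\e$, and the claim follows from $\e\cD(n)\le C\Lambda^2/\e$, a consequence of
\eqref{eq:ident}. \qed

\section{Proof of Proposition~\ref{prop:transfer}: tails}

Fix $k$, $\alpha$ and a point $y$ as in the statement. We may assume that $\Lambda=\Lambda(y)$ is
large. On $y+[-1,1]^d$ the function $\Lambda$ changes by at most a factor $2$. Set
\[
\gamma=\frac{c}{16(|\alpha|+2k+4)},\qquad h=e^{-\gamma\Lambda^3},
\]
and choose $K$ with $\gamma(K-|\alpha|-2k)\ge8C_0+c$. For $\e\in[h^2,2h^2]$, let $\mathsf P_\e$
be the Taylor polynomial of degree $K-1$, at $y$, of $\sum_{l<K}\e^lu_l$. At the points of
$Y_\e$ in the cube $y+[-h,h]^d$, the assumptions give
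\[
|\mathsf P_\e|\le B:=C_K\big(h^Ke^{8C_0\Lambda^3}+h^{-4}e^{-c\Lambda^3/8}\big).
\]
These points are $Ch^2$-dense in the cube. By Markov's inequality, the gradient of
$\mathsf P_\e$ on the cube is at most $C_K/h$ times the supremum of $|\mathsf P_\e|$. Since $h$
is small, this supremum is at most $2B$. Equivalence of norms on polynomials of degree less than
$K$ now gives $|\partial^\alpha\mathsf P_\e(y)|\le C_Kh^{-|\alpha|}B$.

But $\partial^\alpha\mathsf P_\e(y)=\sum_{l<K}\e^l\partial^\alpha u_l(y)$ is a polynomial in
$\e$, and we have bounded it on $[h^2,2h^2]$. Using equivalence of norms once more,
\[
|\partial^\alpha u_k(y)|\le C_Kh^{-|\alpha|-2k}B\le C_{k,\alpha}e^{-c\Lambda^3/16}.
\]

For the remainder, fix $K$ and let $\gamma'=c/(32(K+2))$. If $\e\le e^{-\gamma'\Lambda^3}$, use
\eqref{eq:hyp} with $K'$ terms, where $\gamma'(K'-K)\ge C_0+c$, and estimate the additional terms
by the bound just proved. Otherwise $\Pi_\e$ and $\sum_{k<K}\e^ku_k$ are each at most
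$C_K\e^{-2}e^{-c\Lambda^3/16}\le C_K\e^Ke^{-c\Lambda^3/32}$. \qed

\section{Proof of Theorem~\ref{thm:S}}

Let $g_k(w)=\int s^2p_k(s,w)\,ds$, so that $g_0=g$. By \eqref{eq:ident} and \eqref{eq:scaling},
\[
\Pi_\e:=\sigma\,\Pb(Q(t)=j)=\frac{\sigma^2}4\,\Delta\,\EE H_t(j)^2 .
\]
Insert \eqref{eq:moments} with $\ell=2$ and $K+4$ terms, and apply Taylor's formula with step
$1/\sigma=\chi\e^2/2$. We obtain \eqref{eq:hyp} with $d=1$ and $u_k=f_k$, where
\[
\sum_k\e^kf_k=\sigma^2\sinh^2\Big(\frac{\partial_w}{2\sigma}\Big)\sum_k\e^kg_k .
\]
In particular,
\begin{equation}\label{eq:fk}
f_k=g_k''/4\qquad(0\le k\le3).
\end{equation}
By \eqref{eq:tailQ}, Proposition~\ref{prop:transfer} applies with $\Omega=\R$. It gives the
bounds on the $f_k$, and \eqref{eq:S} when $1+|w|\le1/\e$. When $1+|w|>1/\e$, we may assume that
$\e$ is small, so that $|w|^3\ge c|j-vt|\ge c'\e^{-3}$. Then each term on the left of
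\eqref{eq:S} is separately at most $C_K\e^Ke^{-c|j-vt|}$. For $\e$ bounded below, \eqref{eq:S} is
immediate from \eqref{eq:tailQ}. \qed

\section{Proof of Theorem~\ref{thm:rate}}

\subsection{Integration by parts}

Write $\Phi_\tau=\Phi_0+\tau\Psi_1+\tau^2\Psi_2+\cdots$. Expanding $\varphi$ and $\psi$ gives
\begin{equation}\label{eq:Psi}
\Psi_1=v\Big(\frac{Z^4}4+\frac{wZ^3}3\Big),\qquad\text{and}\qquad
\Psi_2=-\frac{Z^5}{30}-\frac{wZ^4}{24}\quad\text{if }\rho=\tfrac12 .
\end{equation}
We reduce these terms to derivatives of $D:=D_0$. The method is that of the Virasoro constraints
for matrix integrals \cite{ASM95}.

Let $P_r=\sum_i(Z_i^r-W_i^r)$. For a polynomial $X$ in the $P_r$, let $\langle X\rangle$ be the
series $T_0$ over the fixed cycles of Section~\ref{sec:coef}, with $X$ inserted in the integrands.
Let $[X]$ be the right side of \eqref{eq:torus} with $\langle X\rangle$ in place of $\cT$.
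Inserting $P_1$ amounts to applying $-\partial_s$, and inserting $P_2$ to applying $\partial_w$.
The function $T_0/(a-b)$ is holomorphic at the origin, with value $D$, because by
\eqref{eq:Texp} it is a uniform limit on the torus of functions holomorphic in the bidisc.

List the variables $Z_i,W_i$ as $Y_1,\dots,Y_{2N}$, with signs $e_i=1$ for the $Z$'s and $e_i=-1$
for the $W$'s. By Cauchy's determinant formula, the integrand of $T_0$ is
\[
\mathsf I=\prod_{i<l}(Y_i-Y_l)^{2e_ie_l}\prod_iG_0(Y_i)^{e_i}.
\]
The integral of $\sum_i\partial_{Y_i}(Y_i^{r+1}\mathsf I)$ vanishes. In this derivative, the
factors $Y_i^{r+1}$ and the first product contribute $\sum_{m=0}^rP_mP_{r-m}$, where $P_0=0$.
Using $G_0'/G_0=Y^2+2wY-s+(Y-b)^{-1}-(Y-a)^{-1}$, we find for $r=0,1,2$ that
\[
\langle P_{r+3}+2wP_{r+2}-sP_{r+1}\rangle+\mathbf 1_{r=2}\,\langle P_1^2+(b-a)P_1\rangle
=(a^{r+1}\partial_a+b^{r+1}\partial_b)\,T_0 .
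\]
Divide by $a-b$ and average over the torus. The right side gives $D$ for $r=0$ and zero for
$r=1,2$. Thus
\begin{equation}\label{eq:ward}
\begin{gathered}
[P_3]=(1-s\partial_s-2w\partial_w)D,\qquad [P_4]=-2w[P_3]+s\partial_wD,\\
[P_5]=-2w[P_4]+s[P_3]-\partial_s^2D .
\end{gathered}
\end{equation}

\subsection{Evaluation of the corrections}

We first locate the dependence on $q$. Each of $\kappa_1(y),\kappa_2(y)$ has the form
\[
e^{c_1\tau y}\,\frac{c_2\tau}{\sinh(c_2\tau y)}+O(\tau^3)
\]
with complex constants $c_1,c_2$. By the hyperbolic version of Cauchy's formula, the
corresponding determinant is
\[
\det\Big[\frac1{Z_i-W_l}\Big]\,e^{c_1\tau P_1}\Big(1-\frac{c_2^2\tau^2P_1^2}6\Big)+O(\tau^3).
\]
Since $(e^{-y};q)_\infty/y$ is holomorphic and non-zero at $y=0$, the infinite products in
$G_\tau$ contribute a factor $\exp(c_3\tau P_1+c_4\tau^2(a-b)P_1+O(\tau^3))$. We have
$[(a-b)P_1]=0$. Let $\Psi_k$ also stand for $\sum_i(\Psi_k(Z_i)-\Psi_k(W_i))$, and put
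$E_1=[\Psi_1]$ and $E_2=[\Psi_2+\Psi_1^2/2]$. These do not depend on $q$. By \eqref{eq:pk} there
are constants $\alpha_1,\alpha_2$ such that, modulo $\e^3$,
\[
p_0+\e p_1+\e^2p_2
=(1+\alpha_1\e\partial_s+\alpha_2\e^2\partial_s^2)\,\partial_s^2(D+\e E_1+\e^2E_2).
\]

By \eqref{eq:Psi} and \eqref{eq:ward},
\[
E_1=v\Big(-\frac w6[P_3]+\frac s4\,\partial_wD\Big).
\]
By \eqref{eq:D0}, $D-s_+$ decays exponentially as $|s|\to\infty$, together with its derivatives,
and
\[
2\int(D-s_+)\,ds=g,\qquad 6\int s\,(D-s_+)\,ds=m_3 .
\]
Hence $[P_3]$ and $\partial_wD$ decay exponentially in $s$, and
\begin{equation}\label{eq:ints}
2\int[P_3]\,ds=2(g-wg'),\qquad 2\int s[P_3]\,ds=m_3-\tfrac23wm_3',\qquad
2\int s\,\partial_wD\,ds=\tfrac13m_3' .
\end{equation}
As $\EE H_t(j)=0$, we have $0=\int sp_1\,ds=-\alpha_1$. So $g_1=2\int E_1\,ds=vr_1$. Also
$g_2=\int s^2\partial_s^2E_2\,ds+2\alpha_2$, and therefore $g_2''$ does not depend on $q$.

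If $\rho=1/2$, then $\Psi_1=0$, and \eqref{eq:ward} gives
\[
E_2=-\Big(\frac{w^2}{20}+\frac s{30}\Big)[P_3]+\frac{ws}{40}\,\partial_wD+\frac1{30}\,\partial_s^2D .
\]
By \eqref{eq:ints}, $g_2-r_2$ is constant. The formulas for $f_1$ and $f_2$ follow from
\eqref{eq:fk}.

\subsection{The corrections do not vanish}

Let $B$ be a two-sided Brownian motion with $\Var B(x)=2|x|$, and let $\cA$ be an independent
Airy$_2$ process. Let $\mathsf M$ be the maximum of $B(x)+\cA(x)-x^2$, and let $X$ be its almost
surely unique location. By the variational formula \cite[Section 2.1]{CFS18}, $F_w$ is the law of
$\max_x\{B(x)+\cA(x)-(x-w)^2\}$. By stationarity and reflection symmetry, it is also the law of
\[
H_w:=\mathsf M-B(w)\ \ge\ \cA(w)-w^2 .
\]
Let $w>0$ and $\pi(w)=\Pb(X>w)$. We use Gaussian integration by parts, following Pimentel
\cite{Pim22}. Put $\zeta=B(w+h)-B(w)$ and
$\phi(x)=\operatorname{Cov}(B(x),\zeta)=2\min\{(x-w)_+,h\}$. The derivative of $H_w$, as a
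function of $B$, in the direction $\phi$ is $\phi(X)$. For a polynomial $f$ we therefore have
\begin{align*}
\EE f(H_{w+h})-\EE f(H_w)&=-\EE[f'(H_w)\zeta]+\tfrac12\EE[f''(H_w)\zeta^2]+O(h^{3/2})\\
&=\EE[f''(H_w)(h-\phi(X))]+O(h^{3/2}).
\end{align*}
Taking $f(s)=s^2$ and $f(s)=s^3$ gives
\begin{equation}\label{eq:deriv}
g'(w)=2-4\pi(w),\qquad m_3'(w)=-12\,\EE[H_w;X>w].
\end{equation}
By \eqref{eq:ident}, $\EE H_t(j)^2-2w=4\,\EE((Q(t)-vt)/\sigma-w)_+$. So \eqref{eq:tailQ} gives
$0\le g(w)-2w\le Ce^{-cw^3}$, and Theorem~\ref{thm:S} gives $\pi(w)\le Ce^{-cw^3}$. It follows that
\begin{equation}\label{eq:u}
4w\pi(w)\le g-wg'\le Ce^{-cw^3},\qquad |m_3'|\le12\sqrt{g\pi}\le Ce^{-cw^3}.
\end{equation}

We also need a lower bound on $\pi$. Add the function $5w\min\{x_+,2w\}$ to $B$. The new
objective function is at most $\mathsf M+5w^2$ on $(-\infty,w]$, and it equals
$6w^2+B(2w)+\cA(2w)$ at $x=2w$. So for large $w$ its maximizer exceeds $w$ with probability at
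least $1/2$. The added function has squared Cameron--Martin norm $25w^3$. By the Cauchy--Schwarz
inequality, $\pi(w)\ge\frac14e^{-25w^3}$.

The Tracy--Widom tail bound $\Pb(\cA(w)<-y)\le Ce^{-cy^3}$ \cite{BBD08} now gives, for large $w$
and a large constant $C_1$,
\[
\EE[-\cA(w);X>w]\le C_1w\pi(w)+\int_{C_1w}^\infty Ce^{-cy^3}dy\le Cw\pi(w).
\]
Since $H_w\ge\cA(w)-w^2$, we get from \eqref{eq:deriv} that
\begin{equation}\label{eq:m3}
m_3'(w)\le(12w^2+Cw)\,\pi(w).
\end{equation}

By \eqref{eq:u}, both $r_1$ and $\tilde r_2:=r_2+m_3(\infty)/30$ tend to $0$ as $w\to\infty$. By
\eqref{eq:u} and \eqref{eq:m3}, for large $w$,
\begin{align*}
r_1(w)&\le\big(-\tfrac43w^2+w^2+Cw\big)\pi(w),\\
\tilde r_2(w)&\le\big(-\tfrac25w^3+\tfrac{11}{30}w^3+Cw^2\big)\pi(w)+C\int_w^\infty y^2\pi(y)\,dy .
\end{align*}
The first bound is negative for large $w$. The continuous function $e^y\pi(y)$ is positive and
tends to $0$, so there are arbitrarily large $w$ such that $\pi(y)\le e^{w-y}\pi(w)$ for all
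$y\ge w$. For these $w$ the integral is at most $Cw^2\pi(w)$, and the second bound is negative too.
Thus $r_1$ and $\tilde r_2$ tend to $0$ without vanishing identically, so neither is affine. The
last statement of the theorem follows from Theorem~\ref{thm:S} with $K=2$ and $K=3$. \qed

\section{Proof of Proposition~\ref{prop:formula}: the determinant formula}\label{sec:formula}

The argument combines the duality method of \cite{BCS14}, the contour expansion of \cite{BC14},
and the use of power series in $\beta_2$ from \cite{Agg18}. Both sides of \eqref{eq:formula} are
continuous as $q\to0$ with fixed contours, so we assume that $q>0$. We write
$\EE=\EE_{\beta_1,\beta_2}$.

\subsection{Moments}

Let $U_x=q^{J_t(x)}$, $\xi(z)=(1+z)/(1+qz)$ and
\[
f_x(z)=\frac{\xi(z)^x\,e^{t/(1+z)-t/(1+qz)}}{(1-z/\beta_1)(1-\beta_2/(qz))},
\qquad\text{so that}\quad f_j(z)=\frac{\cF(z)}{\cF(qz)} .
\]
Fix $k$. Let $\gamma_A$, $1\le A\le k$, be the union of a very small circle around $-1$ and the
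circle $|z|=\varrho_A$. Here $\varrho_k$ is very small and $\varrho_A<q\varrho_{A+1}$. Assume that
$\beta_2<q\varrho_1$. We claim that, for $x_1\ge\dots\ge x_k$,
\begin{equation}\label{eq:nested}
\EE\prod_{A=1}^kU_{x_A}=(\omega q^{-k};q)_k\oint_{\gamma_1}\!\cdots\oint_{\gamma_k}
\prod_{A<B}\frac{q(z_A-z_B)}{z_A-qz_B}\prod_{A=1}^kf_{x_A}(z_A)\frac{dz_A}{2\pi\I z_A}.
\end{equation}

For $t=0$ we use induction on $k$. If $x_1\ge0$, the only pole inside $\gamma_1$ is $\beta_2/q$.
Its residue gives $\xi(\beta_2/q)^{x_1}$ times the formula for $x_2,\dots,x_k$, with $\beta_2$
replaced by $\beta_2/q$. The factor $U_{x_1}$ has the same effect on the Bernoulli measure.

If $x_1<0$, expand $\gamma_k$ to infinity. There is no pole at $-1/q$ or at infinity. The residue
at $z_k=z_A/q$, for $z_A$ near $-1$, is holomorphic in $z_A$ at $-1$, because $x_A\ge x_k$ and the
factors $z_A-z_B$ in the denominator cancel. So it integrates to zero. The residue at $\beta_1$
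gives $\xi(\beta_1)^{x_k}$ times the formula for $x_1,\dots,x_{k-1}$, with $\beta_1$ replaced by
$q\beta_1$. This is again the effect of $U_{x_k}$.

Next we compare time derivatives. A jump across the bond $(x,x+1)$ changes only $U_x$, so the
generator acts separately on each maximal group of equal $x_A$'s. With $[m]=(1-q^m)/(1-q)$, it maps
$U_x^m$ to
\[
[m]\,U_x^m\big(q^{1-m}\eta_{x+1}(1-\eta_x)-\eta_x(1-\eta_{x+1})\big).
\]
Now $(1-q)\eta_xU_x=U_x-U_{x-1}$ and $(1-q)\eta_{x+1}U_x=q(U_{x+1}-U_x)$. We apply the first
identity to the last member of the group, and the second to the first member. This keeps the $x_A$
ordered, so the left sides of \eqref{eq:nested} solve a closed linear system of finite range with
bounded coefficients. Such a system has only one solution of exponential growth in $x$ with given
initial values.

Call the variables of the group $z_1,\dots,z_m$. On the right side of \eqref{eq:nested}, the system
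multiplies the integrand by
\[
h_1=[m]\big(q^{1-m}X-Y+(1-q^{1-m})XY\big),\qquad X=\frac1{1+z_m},\quad Y=\frac1{1+qz_1},
\]
whereas $\partial_t$ multiplies it by
$h_2=\sum_{i\le m}\big(\frac1{1+z_i}-\frac1{1+qz_i}\big)$. We must show that $I(h_1)=I(h_2)$, where
$I(h)$ is the integral with the multiplier $h$.

If $h$ is $z_i-qz_{i+1}$ times a function symmetric in $z_i,z_{i+1}$, then these two contours can be
made equal, and $I(h)=0$ by antisymmetry. Hence $I(\mathsf T_ih)=qI(h)$ for the Demazure--Lusztig
operators
\[
\mathsf T_ih=qh+\frac{z_i-qz_{i+1}}{z_{i+1}-z_i}\,(h-\mathsf s_ih),
\]
where $\mathsf s_i$ exchanges $z_i$ and $z_{i+1}$. The formula for the Hecke symmetrizer
\cite[Section 5.5]{Mac03} then gives $I(h)=I(\cS_mh)$, where
\[
\cS_mh=\frac1{[1][2]\cdots[m]}\sum_{\pi\in S_m}
\pi\Big(h\prod_{A<B}\frac{z_B-qz_A}{z_B-z_A}\Big),\qquad \cS_m1=1 .
\]
It remains to check that $\cS_mh_1=h_2$, which is clear for $m=1$. Summing the residues in $z$ of
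$\frac1{z(1+z)}\prod_l\frac{z-qz_l}{z-z_l}$ and of $\frac1{z(1+qz)}\prod_l\frac{z_l-qz}{z_l-z}$
gives, in $m-1$ variables,
\[
(1-q^{m-1})\,\cS_{m-1}X=\prod_l\xi(z_l)^{-1}-q^{m-1},\qquad
(1-q^{m-1})\,\cS_{m-1}Y=1-q^{m-1}\prod_l\xi(z_l).
\]
As a function of one variable $z$, the symmetric function $\cS_mh_1$ is bounded at infinity and has
poles only at $-1$ and $-1/q$, both simple. By the last display, the coefficients of $1/(1+z)$ and
$1/(1+qz)$ are
\begin{gather*}
\prod_l\xi(z_l)^{-1}\cdot\big(q^{1-m}+(1-q^{1-m})\cS_{m-1}Y\big)=1,\\
q^{m-1}\prod_l\xi(z_l)\cdot\big(-1+(1-q^{1-m})\cS_{m-1}X\big)=-1 .
\end{gather*}
So $\cS_mh_1-h_2$ is constant. Scaling all variables to $0$ shows that it vanishes. This proves
\eqref{eq:nested}.

\subsection{Moving the contours to $\Gamma$}

Let $f$ be holomorphic on the closed region between $\gamma_1$ and $\Gamma$. Let $M_k[f]$ be the
integral in \eqref{eq:nested} with every $f_{x_A}$ replaced by $f$. We claim that
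$M_k[f]=(q;q)_k\mathcal Z_k[f]$, where, with $e_l=q^{n_l}z_l$,
\[
\mathcal Z_k[f]=\sum_N\frac1{N!}\sum_{\substack{n_1+\dots+n_N=k\\ n_i\ge1}}\oint_{\Gamma^N}
\det\Big[\frac1{z_i-e_l}\Big]\prod_{i=1}^Nf(z_i)f(qz_i)\cdots f(q^{n_i-1}z_i)\frac{dz_i}{2\pi\I}.
\]
The case $k=1$ is clear. For the induction step, call the first variable $y$, and apply the claim to
the other $k-1$ variables and the function $f(z)\,q(y-z)/(y-qz)$. This inserts the factor
$q^{k-1}\prod_i(y-z_i)/(y-e_i)$ into $\mathcal Z_{k-1}[f]$.

Now expand the $y$-contour to $\Gamma$. The residue at $y=e_i$ increases $n_i$ by one, and the
integral over $\Gamma$ creates a new index with $n_i=1$. By Cauchy's determinant formula, in both
cases the result is the integrand of $\mathcal Z_k[f]$, written with the new $n_i$ and $e_i$, times
\[
q^{k}(q^{-n_i}-1)\prod_{l\ne i}\frac{z_l-e_i}{e_l-e_i}.
\]
These factors add up to $1-q^k$, as one sees by summing the residues of
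$x^{-1}\prod_l(z_l-x)/(e_l-x)$. This proves the claim.

Let $\mathsf G$ be independent of the process, with
$\Pb(\mathsf G=M)=(\omega;q)_\infty\omega^M/(q;q)_M$. Then
$\EE q^{-k\mathsf G}=1/(\omega q^{-k};q)_k$. So for each $k$ and all small enough $\beta_2$,
\begin{equation}\label{eq:qmom}
\EE\,q^{k(J-\mathsf G)}=(q;q)_k\,\mathcal Z_k[f_j].
\end{equation}

\subsection{Summation}

For $\zeta\notin(-\infty,0]$ and $q<|y|<1$, let
\[
\Theta_\zeta(y)=-\sum_{m\in\Z}y^{-m}\frac{\zeta q^m}{1+\zeta q^m}.
\]
It extends to $y\neq0$ with simple poles at $q^\Z$, and $\Theta_\zeta(qy)=-\zeta\Theta_\zeta(y)$.
Expanding in geometric series shows that $\Theta_\zeta(y)=-y^{-n}\vartheta(y)$ for
$\zeta=q^{1/2-n}$. By the Cauchy--Binet formula, \eqref{eq:formula} is therefore the case
$\zeta=q^{1/2-n}$ of
\begin{equation}\label{eq:fred}
\EE\frac1{(-\zeta q^{J-\mathsf G};q)_\infty}=\det(1+\mathsf K_\zeta),\qquad
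\mathsf K_\zeta(z,\tilde z)=\oint_{\Gamma'}\frac{\Theta_\zeta(z'/z)\,\cF(z)}{\cF(z')\,(\tilde z-z')}
\,\frac{dz'}{2\pi\I z'},
\end{equation}
where $\mathsf K_\zeta$ acts on $\Gamma$ with the measure $dz/2\pi\I$. Both sides are holomorphic in
$\zeta\notin(-\infty,0]$, and in $\beta_2$ near the segment from $0$ to its given value. It thus
suffices to compare the coefficients of $\beta_2^\ell$, for each $\ell$ and for $0<\zeta<q^\ell$.

On the left, the event $J<-l$ requires more than $l$ initial particles at positive sites of the
interval on which $J$ depends. So the coefficient of $\beta_2^\ell$ in $\Pb(J-\mathsf G=m)$ vanishes
for $m<-\ell$, and it is summable in $m$. We may therefore use
$1/(-x;q)_\infty=\sum_k(-x)^k/(q;q)_k$. By \eqref{eq:qmom}, the result is $\sum_k(-\zeta)^k$ times
the coefficient of $\beta_2^\ell$ in $\mathcal Z_k[f_j]$.

On the right, the Taylor coefficients of $1/\cF(z')$ of order at most $\ell$ are holomorphic inside
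$\Gamma'$, apart from a pole of order at most $\ell$ at $0$. For every function $H$ of this kind and
every $z\in\Gamma$,
\[
\oint_{\Gamma'}\Theta_\zeta(z'/z)H(z')\frac{dz'}{2\pi\I z'}=\sum_{m\ge1}(-\zeta)^mH(q^mz).
\]
For powers of $z'$ this follows by deforming $\Gamma'$ to a circle of radius between $q|z|$ and
$|z|$. The general case follows from Runge's theorem. Inserting this identity into the Fredholm
series gives the same sum over $k$. This proves \eqref{eq:fred}. \qed

\end{document}
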